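\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\realR}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\layer}{\mathcal{S}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title{Asymptotics of interacting fermions at the edge of a potential well in three and more dimensions, at zero and finite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the edge statistics of a trapped Fermi gas in dimension $d\ge3$ with a repulsive pair interaction of arbitrary fixed strength, as the trap grows at fixed chemical potential. All correlation functions in the boundary layer are asymptotically those of free fermions in a linear potential, and the error is small relative to the density even deep in the classically forbidden region. It follows that the outermost particles form a Poisson process, and that in a spherical well the farthest particle has Gumbel fluctuations with an explicit centering. As the temperature rises, the local statistics at the edge pass from the $d$-dimensional Airy process, through its finite temperature deformation, to the $d$-dimensional Moshe--Neuberger--Shapiro process. The same limits hold in the canonical ensemble for typical particle numbers.
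\end{abstract}

\section{Introduction}

The subject of this paper is a gas of fermions which are confined by a potential well and repel each other. Without the repulsion, and for a quadratic well on the line, the positions of the particles are the eigenvalues of the random matrix model of Moshe, Neuberger and Shapiro (MNS) \cite{MNS}. The local limits of that model were found by Johansson \cite{Johansson} in the grand canonical ensemble and by Liechty and Wang \cite{LW} in the canonical ensemble. As the temperature grows, the law of the rightmost particle passes from Tracy--Widom to Gumbel, and the bulk statistics pass from the sine process to the Poisson process.

Much of the interest in these limits comes from cold atoms, and for that reason Dean, Le Doussal, Majumdar and Schehr extended the theory to general wells in $\realR^d$. They derived a universal edge kernel at zero and finite temperature \cite{DLMS16} and, for spherical wells, a Gumbel law for the farthest particle \cite{DLMS17}. See \cite{DLMS19} for a review. At zero temperature the universality of the local statistics was proved by Deleporte and Lambert \cite{DL}.

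All of these works concern free fermions, whose correlation functions are determinants from the outset. The natural question is whether their conclusions survive an interaction. In the bulk one does not expect this. At the edge there is a simple reason for optimism: the density vanishes there, so the particles should rarely meet. This argument was made in one dimension, and tested numerically, by St\'ephan \cite{Stephan}. The difficulty in proving it is that the dilute edge is in contact with a dense bulk, about whose equilibrium state almost nothing is known. The edge carries a vanishing fraction of the energy, so the leading asymptotics of the free energy say nothing about it. Moreover, in dimension $d>1$ the farthest particle is determined by events whose local probability is a negative power of the system size.

Here we prove that the edge is free in every dimension $d\ge3$, for every bounded repulsive interaction of finite range. The interaction is not assumed to be weak, the bulk is not assumed to be dilute, and no mean field scaling is made. To our knowledge this is the first rigorous determination of the edge statistics of an interacting Fermi gas in more than one dimension. For a general well, the result on the outermost particles seems to be new even without interaction.

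\subsection{Notation}

The particles have $m\ge1$ spin states. A point $x$ stands for a position in $\realR^d$ together with a spin, and integrals include the sum over spins. Distances and potentials depend only on positions. One-particle kernels are diagonal in the spin, and we do not display this.

On the fermionic Fock space over $L^2(\realR^d;\mathbb{C}^m)$, we write $a(x)$ and $a(f)=\int\overline{f(x)}a(x)\,dx$ for the annihilation operators, so that $\|a(f)\|=\|f\|_2$. The second quantization of a one-particle operator $h$ is $\dG(h)$, and $\NN=\dG(1)$ is the number of particles. We put $u_\pm=\max(\pm u,0)$.

\subsection{Definition of the model}

Fix $d\ge3$. The Hamiltonian $H$ acts on the $N$-particle space as
\begin{equation}
 H_N=\sum_{i=1}^N\bigl(-\Delta_i+V(x_i/L)\bigr)+\sum_{i<j}w(x_i-x_j),
\end{equation}
and we let $L\to\infty$. The following data are independent of $L$.
\begin{enumerate}[label=(\roman*)]
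\item The well $V\in C^2(\realR^d)$ has bounded second derivatives, and $V(x)\ge c|x|-C$ for some $c>0$. The quadratic well is an example.
\item The interaction $w\ge0$ is even, bounded, measurable and compactly supported.
\item The chemical potential $\mu>\min V$ is such that $\nabla V\ne0$ on $\Sigma=\{V=\mu\}$.
\end{enumerate}
The temperature $T=T_L$ is only required to satisfy
\begin{equation}
 0\le T\le L^{-\kappa}\qquad\text{for some fixed $\kappa>0$.}
\end{equation}
For $T>0$ the state of the gas is $\rho=Z^{-1}e^{-(H-\mu\NN)/T}$. For $T=0$, $\rho$ is any density matrix which commutes with $\NN$ and is supported on the lowest eigenspace of $H-\mu\NN$, for instance a ground state with a definite number of particles. We write $\omega(X)=\Tr\rho X$. The particles form a point process with correlation functions
\begin{equation}
 R^{(k)}(x_1,\dots,x_k)=\omega\bigl(a^*(x_k)\cdots a^*(x_1)a(x_1)\cdots a(x_k)\bigr).
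\end{equation}

The gas occupies the region bounded by $L\Sigma$. Inside it, the Fermi wavelength and the range and strength of $w$ are all of order one. The natural length at the edge is much larger, namely
\begin{equation}\label{eq:lambda}
 \lambda=\min(L^{1/3},T^{-1/2}).
\end{equation}

\subsection{Statement of results}

The reference system is the free gas in a linear potential of slope $F>0$. Writing $x=(x_\parallel,x_\perp)\in\realR\times\realR^{d-1}$, the kernel of $(1+e^{(-\Delta+Fx_\parallel)/T})^{-1}$ is
\begin{equation}\label{eq:KFT}
 K_{F,T}(x,x')=\int_{\realR^{d-1}}\frac{e^{ip\cdot(x_\perp-x'_\perp)}\,dp}{(2\pi)^{d-1}}\int_\realR\frac{\Ai\bigl(\frac{Fx_\parallel-E}{F^{2/3}}\bigr)\Ai\bigl(\frac{Fx'_\parallel-E}{F^{2/3}}\bigr)}{1+e^{(E+|p|^2)/T}}\,\frac{dE}{F^{1/3}}.
\end{equation}
At $T=0$ the Fermi factor is read as the indicator of $E+|p|^2<0$. This is the edge kernel of \cite{DLMS16}. Its one-dimensional version is the Airy kernel at $T=0$, and the crossover kernel of \cite{Johansson,LW} at $T>0$. We denote by $\varrho_{F,T}(r)$ the total density $mK_{F,T}(x,x)$ at $x_\parallel=r$.

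For a point $x$, let $y(x)\in\Sigma$ be the point nearest to $x/L$. It is unique for almost every $x$, and whenever $x/L$ is close to $\Sigma$. Let
\begin{equation}
 h_x=-\Delta+L^{-1}\nabla V(y(x))\cdot\bigl(\,\cdot\,-Ly(x)\bigr),\qquad
 K(x,x')=\frac1{1+e^{h_x/T}}(x,x')\,\mathbf{1}_{|x-x'|\le\lambda^{5/4}}.
\end{equation}
Thus $K(x,\cdot)$ is \eqref{eq:KFT} with $F=|\nabla V(y(x))|/L$, moved rigidly to the point $Ly(x)$ and cut off far beyond the scale $\lambda$. Given $M>0$, the \emph{boundary layer} is
\begin{equation}
 \layer=\bigl\{x:-M\le\lambda^2(V(x/L)-\mu)\le(\log L)^2\bigr\}.
\end{equation}

\begin{thm}\label{thm:det}
Fix $k$, $M$ and $A$. Uniformly for $x_1,\dots,x_k\in\layer$ at mutual distances at least $\lambda^{1-1/(2d)}$,
\begin{equation}\label{eq:main}
 R^{(k)}(x_1,\dots,x_k)=\det\bigl(K(x_i,x_j)\bigr)_{i,j=1}^k+\bigO\bigl((\log L)^{-A}\bigr)\prod_{i=1}^kK(x_i,x_i).
\end{equation}
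Without the condition on the distances, $R^{(k)}\le(\log L)^{C}\prod_iK(x_i,x_i)$ on $\layer^k$ for large $L$.
\end{thm}

At the outer side of $\layer$ the density is smaller than every power of $L$. The points in \eqref{eq:main} may also lie on opposite sides of the cloud. These two features give access to the extreme particles. To each particle $x$ with $V(x/L)>\mu$ we assign the point $y(x)\in\Sigma$ and the height
\begin{equation}\label{eq:height}
 u(x)=-\log\Bigl(L^{d-1}\int_{|x-Ly(x)|}^\infty\varrho_{F,T}(r)\,dr\Bigr),\qquad F=\frac{|\nabla V(y(x))|}L .
\end{equation}

\begin{thm}\label{thm:extreme}
\begin{enumerate}[label=(\alph*)]
\item For every $u_0\in\realR$, the points $(y(x_i),u(x_i))$ in $\Sigma\times[u_0,\infty)$ converge in distribution to the Poisson process of intensity $e^{-u}\,dS(y)\,du$, where $dS$ is the surface measure.
\end{enumerate}
Suppose now that $V$ is radial and that $\Sigma$ is a sphere of radius $r_0$. Let $\mathcal A$ be the area of $L\Sigma$, let $F$ be the common value of $|\nabla V|/L$ on $\Sigma$, and put $\ell=F^{-1/3}$.
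\begin{enumerate}[label=(\alph*),start=2]
\item If $T=0$ and $b>0$ solves $m\mathcal A\ell^{1-d}(8\pi)^{-(d+1)/2}b^{-(d+5)/4}e^{-4b^{3/2}/3}=2$, then
\begin{equation}
 \lim_{L\to\infty}\Prob\Bigl(\max_i|x_i|\le Lr_0+\ell\Bigl(b+\frac u{2\sqrt b}\Bigr)\Bigr)=e^{-e^{-u}}.
\end{equation}
\item If $\liminf TL^{2/3}>0$ and $b=\log\bigl(m\mathcal A(T/4\pi)^{d/2}T/F\bigr)+F^2/(12T^3)$, then
\begin{equation}
 \lim_{L\to\infty}\Prob\Bigl(\max_i|x_i|\le Lr_0+\frac TF(b+u)\Bigr)=e^{-e^{-u}}.
\end{equation}
\end{enumerate}
\end{thm}

For the local statistics there are two regimes of temperature. In each, the limit consists of $m$ independent determinantal processes, one for each spin. Convergence holds in distribution, and locally in $L^1$ for all correlation functions.

\begin{thm}\label{thm:local}
\begin{enumerate}[label=(\alph*)]
\item Let $y\in\Sigma$ and $\ell=(L/|\nabla V(y)|)^{1/3}$, and suppose $T\ell^2\to\tau\in[0,\infty)$. Then the points $(x_i-Ly)/\ell$ converge to the process with kernel $K_{1,\tau}$, where $x_\parallel$ is the coordinate along $\nabla V(y)$.
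\item Suppose $TL^{2/3}\to\infty$, and let $y_L$ satisfy $V(y_L)=\mu+uT$ with $u\in\realR$ fixed. Then the points $\sqrt T(x_i-Ly_L)$ converge to the process with kernel
\begin{equation}\label{eq:MNS}
 \int_{\realR^d}\frac{e^{ip\cdot(x-x')}}{1+e^{u+|p|^2}}\,\frac{dp}{(2\pi)^d}.
\end{equation}
\end{enumerate}
\end{thm}

The kernel \eqref{eq:MNS} is the $d$-dimensional form of the bulk kernel of the MNS model. Finally we fix the number of particles. For $T>0$ let $\Prob_N$ be the canonical ensemble, whose density matrix is proportional to $e^{-H_N/T}$.

\begin{thm}\label{thm:canonical}
Let $T>0$. For each of the limits in Theorems \ref{thm:extreme} and \ref{thm:local} there are sets of integers $I_L$, with $\Prob(\NN\in I_L)\to1$, such that the same limit holds under $\Prob_{N_L}$ for every choice of $N_L\in I_L$.
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The interaction appears in none of the formulas. It enters only through the relation between $\mu$ and the number of particles, which we never need to compute.
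\item The proof also gives a pointwise bound on the density in all of $\realR^d$,
\[
 R^{(1)}(x)\le C\bigl(T+L^{-2/3}+(\mu-V(x/L))_+\bigr)^{d/2},
\]
with $C$ independent of $w$. This is Lemma \ref{lem:pointwise} in the original units.
\item In edge units the integral of the interaction is of order $\lambda^{2-d}$, which is why we assume $d\ge3$. We do not treat hard cores or attractive forces, and Theorem \ref{thm:canonical} says nothing about exceptional particle numbers.
\end{enumerate}
\end{rmk}

\subsection{Related models and methods}

The free gas in a linear potential is known in density functional theory as the Airy gas \cite{KM}. For a gas that is dilute everywhere, the leading interaction corrections to the energy and the pressure were established in \cite{LSS,Seiringer}. In one dimension, the inverse square interaction is solvable and does change the edge statistics, which become those of a $\beta$-ensemble \cite{SLMS,Stephan}.

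Our proof moves annihilation operators along imaginary time in the full interacting state. Since $w\ge0$, a tagged particle can only be damped by the others. This is the idea behind the inequalities of M.~and T.~Hoffmann-Ostenhof \cite{HO} for atomic densities. We use it in Schatten norms, together with localization in Fock space \cite{Lewin} and the exponential weights of Davies \cite{Davies}, to bound products of annihilation operators pointwise. These bounds show that a particle in the forbidden region can be pulled back to the turning point as if it were free. Once all particles are there, Gaudin's proof of Wick's theorem \cite{Gaudin} goes through with small errors.

\subsection*{Outline}

Section \ref{sec:apriori} contains the pointwise bounds. Theorem \ref{thm:det} is proved in Section \ref{sec:det}, and Theorems \ref{thm:extreme}--\ref{thm:canonical} are deduced from it in Section \ref{sec:limits}.

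\section{Preliminary estimates}\label{sec:apriori}

\subsection{Rescaling}

From now on lengths are measured in units of $\lambda$ and energies in units of $\lambda^{-2}$. We keep the symbols $R^{(k)},K,h_x,\layer$ for the rescaled objects. Put
\[
 U(x)=\lambda^2\bigl(V(\lambda x/L)-\mu\bigr),\quad W(x)=\lambda^2w(\lambda x),\quad \beta=\frac1{T\lambda^2},\quad \sigma=\frac{\lambda^3}L,\quad\Lambda=\log L .
\]
Then $\beta\in[1,\infty]$ and $\sigma\le1$, with $\sigma=1$ whenever $\beta>1$. Also $\lambda$ is at least a fixed positive power of $L$. Since $|\nabla V|^2\le C(V-\min V)$, we have
\begin{equation}\label{eq:basic}
 |\nabla^2U|\le C\sigma^2\lambda^{-2},\quad|\nabla U|^2\le C(1+\lambda^{-2}U_+),\quad\|W\|_1\le C\lambda^{2-d},\quad\|W\|_2\le C\lambda^{2-d/2}.
\end{equation}
In particular $U_-$ is Lipschitz, uniformly in $L$. The constants $C,c$ never depend on $L$ or $T$, and $L$ is always large.

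Let $\HH$ be the rescaled operator $\lambda^2(H-\mu\NN)$, shifted by a constant so that $\Tr e^{-\beta\HH}=1$, or so that $\min\operatorname{spec}\HH=0$ if $\beta=\infty$. For finite $s\in[0,\beta]$, let $\|\cdot\|_{(s)}$ be the Schatten norm of exponent $\beta/s$. If $\beta=\infty$ this is the operator norm. By H\"older's inequality,
\begin{equation}\label{eq:holder}
 \|e^{-s\HH}\|_{(s)}=1,\qquad\|XY\|_{(s+t)}\le\|X\|_{(s)}\|Y\|_{(t)}.
\end{equation}
Let $\Omega=\rho^{1/2}$. For $s\le\beta/2$ let $\Omega_s=e^{-(\beta/2-s)\HH}$, with $\Omega_s=\Omega$ if $\beta=\infty$. In both cases
\begin{equation}\label{eq:Omega}
 \Omega_0=\Omega,\qquad\Omega_s=e^{-t\HH}\Omega_{s+t},\qquad\|X\Omega_s\|_{\mathrm{HS}}\le\|X\|_{(s)},
\end{equation}
and $R^{(k)}(x_1,\dots,x_k)=\|a(x_1)\cdots a(x_k)\Omega\|_{\mathrm{HS}}^2$.

\subsection{The gain from a local well}

The free energy of a Hamiltonian $\HH'$ is the infimum of $\Tr\HH'\Gamma-\beta^{-1}S(\Gamma)$ over density matrices $\Gamma$, where $S$ is the entropy. The free energy of $\HH$ is zero. The next lemma is where the Pauli principle limits the density.

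\begin{lem}\label{lem:stable}
Let $x\in\realR^d$, $0<s\le(1+U_-(x))^{-1}$ and $q(y)=e^{-|y-x|/\sqrt s}$. The free energy of $\HH-3s^{-1}\dG(q)$ is at least $-C/s$.
\end{lem}

\begin{proof}
After translating and rescaling by $\sqrt s$, we may assume that $x=0$ and $s=1$, that the temperature is at most $1$, and that $U(y)\ge-C(1+|y|)$. Let $\Gamma$ be a state of finite energy commuting with $\NN$. Denote by $\gamma$, $\varrho$ and $t$ its one-particle density matrix, its density and its kinetic energy density.

Put $\phi=\sqrt q$, $\chi=\sin\phi$ and $\xi=\cos\phi$. Then $cq\le\chi^2\le q$ and $|\nabla\phi|^2\le q$. The isometry $f\mapsto(\xi f,\chi f)$ induces an isometry from the Fock space into the tensor product of two Fock spaces. The image of $\Gamma$ has marginals $\Gamma_\xi$ and $\Gamma_\chi$, whose $k$-particle density matrices are those of $\Gamma$ multiplied on both sides by $\xi^{\otimes k}$ and $\chi^{\otimes k}$ respectively \cite{Lewin}. The identity $|\nabla f|^2=|\nabla(\xi f)|^2+|\nabla(\chi f)|^2-|\nabla\phi|^2|f|^2$ and the inequality $W\ge0$ give
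\[
 \Tr\HH\Gamma\ge\Tr\HH\Gamma_\xi+\Tr(-\Delta\,\chi\gamma\chi)-C\int(1+|y|)q\varrho .
\]
By subadditivity of the entropy, and the Gibbs variational principle for $\frac12\dG(-\Delta+|y|)$,
\[
 S(\Gamma)-S(\Gamma_\xi)\le S(\Gamma_\chi)\le\tfrac12\Tr\bigl((-\Delta+|y|)\chi\gamma\chi\bigr)+C .
\]
Since $\Tr\HH\Gamma_\xi-\beta^{-1}S(\Gamma_\xi)\ge0$ and $\Tr(-\Delta\,\chi\gamma\chi)\ge c\int qt-C\int q\varrho$, we obtain
\begin{equation}\label{eq:stab}
 \Tr(\HH-3\dG(q))\Gamma-\beta^{-1}S(\Gamma)\ge c\int qt-C\int(1+|y|)q\varrho-C .
\end{equation}
Let $Q$ be a unit cube and $E\ge0$. As $0\le\gamma\le1$, summing over the Neumann eigenvalues of $Q$ below $E$ gives $\int_Qt\ge E\int_Q\varrho-C(1+E)^{1+d/2}$. Tile $\realR^d$ by unit cubes with centers $y_Q$, and take $E=C'(1+|y_Q|)$ with $C'$ large. The right-hand side of \eqref{eq:stab} is then at least $-C-C\sum_Qe^{-|y_Q|}(1+|y_Q|)^{1+d/2}$, which is a finite constant.
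\end{proof}

\subsection{Pointwise bounds on annihilation operators}

A \emph{damped propagator} of length $s$ is the solution operator, over a time interval of length $s$, of
\[
 \partial_u\psi=-(\HH+\dG(v_u))\psi,
\]
where $v_u(y)\ge0$ is bounded and measurable. An example is $e^{-s\HH}$. Let $B$ be Brownian motion with generator $\Delta$ and constant spin. Write the Feynman--Kac formula for a damped propagator $P$ of length $s$, and condition on the path of one particle. This gives
\begin{equation}\label{eq:FK}
 a(x)P=\E_x\bigl[\zeta(B)\,P^B\,a(B_s)\bigr],\qquad0\le\zeta(B)\le e^{-\int_0^sU(B_u)\,du}.
\end{equation}
Here $P^B$ is again a damped propagator, with $v_u$ replaced by $v_u+W(\cdot-B_{s-u})$.

\begin{lem}\label{lem:weight}
Let $P$ be a damped propagator of length $s\le\beta$, and let $q$ be a bounded Lipschitz function. Put $\HH'=\HH-\dG(q/s+|\nabla q|^2)$. Then $\|e^{\dG(q)}P\|_{(s)}\le\|e^{-s\HH'}\|_{(s)}$. In particular $\|P\|_{(s)}\le1$.
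\end{lem}

\begin{proof}
Fix the number of particles. Let $\psi_u$ solve the damped equation and put $\tilde\psi_u=e^{u\,\dG(q)/s}\psi_u$. Integration by parts gives
\[
 \tfrac12\partial_u\|\tilde\psi_u\|^2=-\bigl\langle\tilde\psi_u,\bigl(\HH+\dG(v_u-q/s-(u/s)^2|\nabla q|^2)\bigr)\tilde\psi_u\bigr\rangle\le-\langle\tilde\psi_u,\HH'\tilde\psi_u\rangle .
\]
Hence $\|e^{\dG(q)}P\|\le\|e^{-s\HH'}\|$. The same computation applies on the $j$-th exterior power of the Hilbert space. It shows that the product of the $j$ largest singular values of $e^{\dG(q)}P$ is at most the corresponding product for $e^{-s\HH'}$, for every $j$. This implies the inequality for all Schatten norms \cite[Chapter 1]{Simon}. We then sum over the number of particles, or take the supremum if $\beta=\infty$.
\end{proof}

\begin{lem}\label{lem:pointwise}
Let $P$ be a damped propagator of length $s\le\beta$, and let $0\le u_1<\dots<u_k<u_{k+1}=s$. Then
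\begin{equation}\label{eq:product}
 \|a(x_1)\cdots a(x_k)P\|_{(s)}\le C^k\prod_{i=1}^k\E_{x_i}\Bigl[e^{-\int_0^{u_i}U(B)}\Bigl(1+\frac1{u_{i+1}-u_i}+U_-(B_{u_i})\Bigr)^{d/4}\Bigr].
\end{equation}
In particular,
\begin{equation}\label{eq:pauli}
 \|a(x_1)\cdots a(x_k)P\|_{(s)}\le C_k\Bigl(1+\frac1s+\sum_iU_-(x_i)\Bigr)^{kd/4}.
\end{equation}
\end{lem}

\begin{proof}
We first prove \eqref{eq:pauli} for $k=1$. A right factor of $P$ can be discarded, by \eqref{eq:holder} and Lemma \ref{lem:weight}, so we may assume $s\le(1+U_-(x))^{-1}$. Write $P=P_1P_2$ with both factors of length $s/2$, and let $q$ be as in Lemma \ref{lem:stable}. Since $2q/s+|\nabla q|^2\le3q/s$, Lemmas \ref{lem:stable} and \ref{lem:weight} give
\[
 \|\dG(q)^{1/2}P_2\|_{(s/2)}\le\|e^{\dG(q)}P_2\|_{(s/2)}\le C .
\]
Conditioning \eqref{eq:FK} on the endpoint of $B$, and using $U(y)\ge-1/s-C|y-x|$, we get
\[
 a(x)P_1=\int G(y)a(y)\,dy,\qquad\|G(y)\|_{(s/2)}\le Cs^{-d/2}e^{-|x-y|^2/(4s)}.
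\]
Thus $a(x)P$ is the product of the row operator $(q(y)^{-1/2}G(y))_y$ and the column operator $(q(y)^{1/2}a(y)P_2)_y$. The column has the same norm as $\dG(q)^{1/2}P_2$. The squared norm of the row is
\[
 \Bigl\|\int G(y)G(y)^*\frac{dy}{q(y)}\Bigr\|_{(s)}\le\int\|G(y)\|_{(s/2)}^2\frac{dy}{q(y)}\le Cs^{-d/2}.
\]
H\"older's inequality now gives \eqref{eq:pauli} for $k=1$.

For \eqref{eq:product}, write $P=P_1P_2$ with lengths $u_k$ and $s-u_k$. By \eqref{eq:FK},
\[
 a(x_1)\cdots a(x_k)P=\E_{x_k}\bigl[\zeta(B)\;a(x_1)\cdots a(x_{k-1})P_1^B\;\,a(B_{u_k})P_2\bigr].
\]
Apply the case just proved to $a(B_{u_k})P_2$, and induction to the other factor. Finally, \eqref{eq:pauli} follows from \eqref{eq:product} with $u_i=\frac{i-1}k\min\bigl(s,(1+\sum_jU_-(x_j))^{-1}\bigr)$.
\end{proof}

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

We write $X\prec Y$ if $|X|\le\Lambda^CY$ for some $C$, and call a quantity \emph{negligible} if it is $\bigO(\Lambda^{-A})$ for every $A$. All such bounds are uniform in the points of $\layer$ involved.

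With Theorem \ref{thm:canonical} in mind we prove slightly more than \eqref{eq:main}. Let $\theta:\mathbb Z\to[-1,1]$ be arbitrary, and define $R^{(k)}_\theta$ by inserting the factor $\theta(\NN)$ in the definition of $R^{(k)}$. We show that, for points of $\layer$ at mutual distances at least $\lambda^{-1/(2d)}$ and uniformly in $\theta$,
\begin{equation}\label{eq:maintheta}
 R^{(k)}_\theta(x_1,\dots,x_k)=\omega(\theta(\NN))\det\bigl(K(x_i,x_j)\bigr)+\bigO(\Lambda^{-A})\prod_iK(x_i,x_i).
\end{equation}
Throughout, $n(E)=(1+e^{\beta E})^{-1}$ and $\delta=\Lambda^{-3}$.

\subsection{The linear potential}

Let $z\in\layer$, let $\bar z$ be the nearest point of $\{U=0\}$, and put $F=\nabla U(\bar z)$ and $U_z(y)=F\cdot(y-\bar z)$. Then $h_z=-\Delta+U_z$. We have $c\sigma\le|F|\le C\sigma$ and $|z-\bar z|\le C\Lambda^2/\sigma$, so \eqref{eq:basic} gives
\begin{equation}\label{eq:taylor}
 |U(y)-U_z(y)|\le C\lambda^{-2}(\Lambda^4+|y-z|^2)\qquad\text{for all $y$.}
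\end{equation}
The heat kernel of $h_z$ is Gaussian:
\begin{equation}\label{eq:heat}
 p^z_s(y):=e^{-sh_z}(y,z)=\frac{e^{-S_z(s)}}{(4\pi s)^{d/2}}e^{-|y-z+s^2F|^2/(4s)},\qquad S_z(s)=sU_z(z)-\frac{s^3|F|^2}3 .
\end{equation}
Define
\begin{equation}
 t_z=\min\Bigl(\frac\beta2,\ \max\Bigl(\frac12,\frac{\sqrt{U_z(z)_+}}{|F|}\Bigr)\Bigr),\qquad G_z=e^{-S_z(t_z)}.
\end{equation}
Apart from the cutoffs, $t_z$ is the time at which the center of \eqref{eq:heat} reaches the turning point. We have $1/2\le t_z\le C\Lambda$. Changing $t_z$ by $\bigO(\delta)$ changes $G_z$ by a bounded factor.

\begin{lem}\label{lem:lower}
For $z\in\layer$ we have $G_z^2\prec K(z,z)$.
\end{lem}

\begin{proof}
Put $v=U_z(z)$, so $v\ge-M-1$. If $\beta=1$, then $G_z^2\le Ce^{-v}$, and by the Cauchy--Schwarz inequality
\[
 K(z,z)\ge\frac{e^{-h_z}(z,z)^2}{e^{-h_z}(z,z)+e^{-2h_z}(z,z)}\ge ce^{-v}.
\]
If $\beta>1$, then $|F|$ is of order one and we use \eqref{eq:KFT}. For $v\le|F|^2/4$ we have $G_z\le C$, and the region $E\in[-2,-1]$, $|p|\le1$ gives $K(z,z)\ge c$.

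For $v>|F|^2/4$, put $t=t_z$ and $E_0=v-t^2|F|^2\ge0$. Either $E_0=0$ or $2t=\beta$. So in the region $E_0-2/t<E<E_0-1/t$, $|p|^2<1/t$, the Fermi factor is at least $\frac12e^{-2tE_0}$. There the product of the Airy functions is at least $ct^{-1}e^{-4t^3|F|^2/3}$. The claim follows because $2tE_0+\frac43t^3|F|^2=2S_z(t)$.
\end{proof}

We say that $f$ is \emph{regular at $z$} if each Schwartz seminorm of $f(z+\cdot)$ is $\prec1$. For instance, $p^z_s/G_z$ is regular at $z$ if $s=t_z+\bigO(\delta)$. The operator $e^{ith_z}$ is the free evolution composed with a translation by a multiple of $t^2F$, a modulation by $tF$ and a constant phase \cite{AH}. This has two consequences for a function $f$ regular at $z$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $\sup|\psi^{(j)}|\prec1$ for each $j\ge0$, then $\psi(h_z)f$ is regular at $z$. Indeed, $(1+h_z^2)f$ is regular, its seminorms grow polynomially in $t$ under $e^{ith_z}$, and each absolute moment of the Fourier transform of $\psi(E)/(1+E^2)$ is $\prec1$.
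\item\label{R2} The spectral measure of $h_z$ in $f$ has a density $\prec1$. Indeed, $|\langle f,e^{ith_z}f\rangle|$ is at most $\min(\|f\|_2^2,|t|^{-d/2}\|f\|_1^2)$, which is integrable in $t$.
\end{enumerate}

\subsection{The commutator with the Hamiltonian}

Let $\WW_x=\int W(x-y)a^*(y)a(y)\,dy$ be the potential felt by a particle at $x$. For an operator $Y$ and $u+s\le\beta/2$, we have
\begin{align}
 \|e^{-u\HH}\WW_xY\|_{(u+s)}&\le\int W(x-y)\,\|a(y)e^{-u\HH}\|_{(u)}\|a(y)Y\|_{(s)}\,dy,\label{eq:W1}\\
 \|\WW_xY\|^2_{(s)}&\le\int W(x-y)^2\|a(y)Y\|_{(s)}^2\,dy\notag\\
 &\qquad+\iint W(x-y)W(x-y')\|a(y)a(y')Y\|_{(s)}^2\,dy\,dy'.\label{eq:W2}
\end{align}
The first is H\"older's inequality. The second follows from normal ordering of $\WW_x^2$ and the triangle inequality for $\|Y^*\WW_x^2Y\|_{(2s)}$.

For $f$ regular at $z$, the canonical anticommutation relations give
\begin{equation}\label{eq:comm}
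 [a(f),\HH]=a(h_zf)+\RR(f),\qquad\RR(f)=a((U-U_z)f)+\int\overline{f(x)}\,\WW_xa(x)\,dx .
\end{equation}
The size of the remainder is described by the nonincreasing function
\[
 \varepsilon(u)=\lambda^{-2}+\min\bigl(\lambda^{2-d/2},\ \lambda^{2-d}(1+1/u)^{d/2}\bigr).
\]
Splitting the integral at $u=1/\lambda$ and using $d\ge3$, we find
\begin{equation}\label{eq:inteps}
 \int_0^t\varepsilon(u)\,du\prec\lambda^{-1/2}\quad\text{if $t\prec1$},\qquad\varepsilon(\delta)\prec\lambda^{-1}.
\end{equation}

\begin{lem}\label{lem:remainder}
If $f$ is regular at $z\in\layer$ and $0<u\le\delta$, then
\[
 \|e^{-u\HH}\RR(f)e^{-\delta\HH}\|_{(u+\delta)}+\|e^{-\delta\HH}\RR(f)e^{-u\HH}\|_{(u+\delta)}\prec\varepsilon(u).
\]
\end{lem}

\begin{proof}
The first term of $\RR(f)$ has operator norm $\prec\lambda^{-2}$ by \eqref{eq:taylor}. Call the second term $\RR'$. Since $U_-(y)\le C(1+|y-z|)$, the bounds \eqref{eq:pauli} grow polynomially in the distance from $z$, and this growth is absorbed by the decay of $f$. So \eqref{eq:W1} bounds both norms for $\RR'$ by $\prec\|W\|_1(1+1/u)^{d/2}$, and \eqref{eq:W2} gives $\|\RR'e^{-\delta\HH}\|_{(\delta)}\prec\lambda^{2-d/2}$.

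It remains to prove the last bound for the adjoint of $\RR'$. Put $f^y=fW(\cdot-y)$ and $Z_y=a^*(f^y)a(y)e^{-\delta\HH}$. Then $(\RR')^*e^{-\delta\HH}=-\int a^*(y)Z_y\,dy$, and anticommuting once gives
\begin{equation}\label{eq:adjoint}
 \|(\RR')^*e^{-\delta\HH}\|^2_{(\delta)}\le\int\|Z_y\|^2_{(\delta)}\,dy+\iint\|a(y')Z_y\|_{(\delta)}\|a(y)Z_{y'}\|_{(\delta)}\,dy\,dy'.
\end{equation}
We have $\|f^y\|_2\prec\|W\|_2(1+|y-z|)^{-p}$ for every $p$, and
\[
 a(y')Z_y=f^y(y')\,a(y)e^{-\delta\HH}-a^*(f^y)a(y')a(y)e^{-\delta\HH}.
\]
By \eqref{eq:pauli}, the right-hand side of \eqref{eq:adjoint} is $\prec\|W\|_2^2+\|W\|_1\|W\|_2\le C\lambda^{4-d}$.
\end{proof}

As a first application, we show that the distribution of $\NN$ varies slowly unless the temperature is very low. This is needed only when $\theta$ is not constant.

\begin{lem}\label{lem:number}
If $\beta\prec1$, then $\omega(\theta(\NN+1))-\omega(\theta(\NN))$ is negligible, uniformly in $\theta$.
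\end{lem}

\begin{proof}
Fix $A$, and put $J=\lceil\Lambda^A\rceil$ and $\eta=1/(\beta J^2)$. Take $z$ with $U(z)=0$. There are orthonormal functions $f_1,\dots,f_J$, regular at $z$, with $\|h_zf_i\|_2\le C\eta$. If $|F|\le\eta^2$, take disjoint bumps of width $\eta^{-1/2}$ centered on the hyperplane $U_z=0$. If $|F|>\eta^2$, take disjoint bumps of width $\eta$ centered on this hyperplane, and apply the unitary Fourier multiplier that conjugates $U_z$ to $h_z$. Its phase is a cubic polynomial with coefficients $\bigO(1/|F|)$, so it preserves regularity.

By \eqref{eq:comm}, Lemma \ref{lem:remainder} and \eqref{eq:inteps},
\[
 \|[a(f_i),\Omega]\|_{\mathrm{HS}}\le\int_0^{\beta/2}\|e^{-u\HH}[a(f_i),\HH]\Omega_u\|_{\mathrm{HS}}\,du\le CJ^{-2}.
\]
Hence conjugation by the unitary $a(f_i)+a^*(f_i)$ changes $\rho$ by $\bigO(J^{-2})$ in trace norm. This conjugation replaces $\nu_i=a^*(f_i)a(f_i)$ by $1-\nu_i$, and fixes the other $\nu_j$ as well as $\NN-\sum_j\nu_j$. Averaging over all products of these conjugations, we see that the law of $\NN$ is within $\bigO(1/J)$, in total variation, of a convolution with the binomial law of parameters $(J,1/2)$. A unit shift changes such a convolution by $\bigO(J^{-1/2})$.
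\end{proof}

\subsection{Wick's theorem for regular functions}

For times $u_1<\dots<u_r<u_1+\beta$ define
\begin{equation}\label{eq:trace}
 \langle X_1(u_1)\cdots X_r(u_r)\rangle_\theta=\Tr\bigl[\theta(\NN)\,e^{-(\beta-u_r+u_1)\HH}X_1e^{-(u_2-u_1)\HH}X_2\cdots e^{-(u_r-u_{r-1})\HH}X_r\bigr].
\end{equation}
If $\beta=\infty$, the first exponential is replaced by $\rho$. By \eqref{eq:holder}, this trace is bounded by $\prod_i\|X_i\|$. We regard the times as points on a circle of length $\beta$, or on a line if $\beta=\infty$.

\begin{prop}\label{prop:wick}
Let $s_k<\dots<s_1<t_1<\dots<t_k<s_k+\beta$ be times of size $\prec1$, at mutual distances at least $2\delta$ on the circle. Let $f_i$ be regular at $z_i\in\layer$, and let $\|g_j\|_2\prec1$. Then, up to an error that is negligible uniformly in $\theta$,
\begin{multline}\label{eq:wick}
 \bigl\langle a^*(g_k)(s_k)\cdots a^*(g_1)(s_1)\,a(f_1)(t_1)\cdots a(f_k)(t_k)\bigr\rangle_\theta\\
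 =\omega(\theta(\NN))\det\Bigl(\bigl\langle f_i,n(h_{z_i})e^{(t_i-s_j)h_{z_i}}g_j\bigr\rangle\Bigr)_{i,j=1}^k .
\end{multline}
\end{prop}

\begin{proof}
Note that $0\le n(E)e^{uE}\le1$ for $0\le u\le\beta$. We use induction on $k$, the case $k=0$ being trivial. Write $f=f_1$, $h=h_{z_1}$ and $t=t_1$. Let $D=\Lambda^A$ with $A$ large, and write $\prec_A$ when the implicit exponent may depend on $A$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Split
\begin{equation}\label{eq:split}
 f=\chi(Dh)f+f_++f_-,\qquad f_\pm=\mathbf{1}_{\pm h>0}\,(1-\chi(Dh))f .
\end{equation}
By \ref{R2}, the first piece contributes $\prec D^{-1/2}$ to each side of \eqref{eq:wick}.

We now slide $a(f_+)$ around the circle to the right and $a(f_-)$ to the left, indefinitely. At time $u$ the moving operator is $a(\varphi_u)$, with $\varphi_u=e^{-(u-t)h}f_\pm$. By \ref{R1}, the function $e^{|u-t|/(2D)}\varphi_u$ is regular, with exponents that depend on $A$ but not on $u$. In particular the trace tends to zero as $|u|\to\infty$.

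While $u$ lies in a gap between the other $2k-1$ operators, \eqref{eq:comm} shows that the derivative of the trace in $u$ is the same trace with $\RR(\varphi_u)$ in place of $a(\varphi_u)$. One end of the gap is at distance at least $\delta$ from $u$. The factor $\theta(\NN)$ commutes with $\HH$, so it does not count as an end. If $r$ is the distance to the nearer end, Lemma \ref{lem:remainder} and \eqref{eq:holder} bound the derivative by $\prec_Ae^{-|u-t|/(2D)}\varepsilon(\min(r,\delta))$. By \eqref{eq:inteps}, its integral over the whole motion is $\prec_A\lambda^{-1/2}$.

At the end of a gap we anticommute. Passing $a(f_i)$ changes the sign. Passing $a^*(g_j)$ changes the sign and produces a term in which the two operators are replaced by $\langle\varphi_u,g_j\rangle$. Passing $\theta(\NN)$ shifts the argument of $\theta$ by one. A full turn changes the sign, because $2k-1$ is odd. Let $\Pi_j$ be the product in \eqref{eq:wick} with $a(f_1)$ and $a^*(g_j)$ removed. Up to the errors found above, the left-hand side of \eqref{eq:wick} therefore equals
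\[
 \sum_{j=1}^k(-1)^{j-1}\sum_{l\in\mathbb Z}c_{j,l}\,\langle\Pi_j\rangle_{\theta(\cdot-l)},\qquad
 c_{j,l}=\begin{cases}(-1)^l\langle e^{(t-s_j+l\beta)h}f_-,g_j\rangle,&l\ge0,\\(-1)^{l+1}\langle e^{(t-s_j+l\beta)h}f_+,g_j\rangle,&l<0.\end{cases}
\]
If $\beta=\infty$, only $l=0$ occurs. We have $c_{j,l}\prec e^{-|t-s_j+l\beta|/D}$, and summing the geometric series gives
\[
 \sum_lc_{j,l}=\langle f_++f_-,\,n(h)e^{(t-s_j)h}g_j\rangle .
\]

By induction, $\langle\Pi_j\rangle_{\theta(\cdot-l)}$ equals $\omega(\theta(\NN-l))$ times the $(1,j)$ minor of the matrix in \eqref{eq:wick}, up to a negligible error. Here we may replace $\omega(\theta(\NN-l))$ by $\omega(\theta(\NN))$. If $\beta\le D^2$ this follows from Lemma \ref{lem:number}, and if $\beta>D^2$ the terms with $l\ne0$ are negligible. What remains is the expansion of the determinant along its first row. The total error is $\prec D^{-1/2}$, with an exponent independent of $A$, and $A$ is arbitrary.
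\end{proof}

\subsection{From the forbidden region to the turning point}

Let $x_1,\dots,x_k\in\layer$, labeled so that $t_{x_1}\le\dots\le t_{x_k}$. Put
\[
 t_0=0,\qquad t_i=t_{x_i}-2(k+1-i)\delta,\qquad G_i=G_{x_i},\qquad g_i=p^{x_i}_{t_i}.
\]
Consecutive times differ by at least $2\delta$, and $t_k+2\delta\le\beta/2$. Moreover $g_i/G_i$ is regular at $x_i$.

\begin{prop}\label{prop:pull}
Let $Y_0=a(x_1)\cdots a(x_k)\Omega$ and
\[
 Y=e^{-t_1\HH}a(g_1)e^{-(t_2-t_1)\HH}a(g_2)\cdots e^{-(t_k-t_{k-1})\HH}a(g_k)\Omega_{t_k}.
\]
Then $\|Y_0\|_{\mathrm{HS}}\prec\prod_iG_i$. If the points are at mutual distances at least $\lambda^{-1/(2d)}$, then
\[
 \|Y-Y_0\|_{\mathrm{HS}}\prec\lambda^{-1/2}\prod_iG_i .
\]
\end{prop}

\begin{proof}
We first estimate the factors in \eqref{eq:product}. For $u\prec1$ put
\[
 \Phi_u(y)=\E_y\bigl[e^{-\int_0^uU(B)}(1+\delta^{-1}+U_-(B_u))^{d/4}\bigr].
\]
Let $z\in\layer$. The weight $e^{-\int_0^uU_z(B)}$ has mean $e^{-uU_z(y)+u^3|F|^2/3}$. By the Cameron--Martin formula, tilting by it shifts the path by a deterministic function of size $\prec1$. Together with \eqref{eq:taylor} this gives
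\begin{equation}\label{eq:Phi}
 \Phi_u(y)\prec(1+|y-z|)^{d/4}\exp\bigl(-uU_z(y)+u^3|F|^2/3+\lambda^{-1}|y-z|^2\bigr).
\end{equation}
In particular $\Phi_{t_i}(x_i)\prec G_i$. The first claim follows from \eqref{eq:Omega} and \eqref{eq:product} with $u_i=t_i$ and $u_{k+1}=t_k+\delta$.

For $0<s\le t_i$ put $u_i=t_i-s+\delta$ and
\[
 M_i(y)=p^{x_i}_s(y)\,\Phi_{u_i}(y)\,(1+|y-x_i|)^{d}.
\]
Multiplying \eqref{eq:heat} by \eqref{eq:Phi} and completing the square, we get
\[
 M_i(y)\prec G_i\,s^{-d/2}\exp\bigl(-|y-x_i+(s^2+2su_i)F|^2/(8s)\bigr).
\]
The shift $(s^2+2su_i)F$ is $\prec\sqrt s$. Therefore
\begin{equation}\label{eq:M}
 \int M_i(y)\,dy\prec G_i,\qquad M_i(y)\prec G_i\,|y-x_i|^{-d}.
\end{equation}

We interpolate between $Y_0$ and $Y$ by moving all the operators together and leaving the $i$-th one behind at time $t_i$. For $t_j<s\le t_{j+1}$ set
\[
 Y(s)=Z_j\,e^{-(s-t_j)\HH}a(p_s^{x_{j+1}})\cdots a(p_s^{x_k})\,\Omega_s,\qquad Z_j=e^{-t_1\HH}a(g_1)\cdots e^{-(t_j-t_{j-1})\HH}a(g_j),
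\]
with $Z_0=1$. Then $\|Z_j\|_{(t_j)}\le C\prod_{i\le j}G_i$. The matrix elements of $Y(s)$ between eigenvectors of $\HH$ are continuous in $s$, and tend to those of $Y_0$ as $s\to0$. Also $Y(t_k)=Y$. So it suffices to bound $\int_0^{t_k}\|Y'(s)\|_{\mathrm{HS}}\,ds$.

Since $p^z_s$ solves the heat equation for $h_z$, the kinetic terms cancel in the derivative, and
\[
 Y'(s)=Z_j\,e^{-(s-t_j)\HH}\int\prod_{i>j}p_s^{x_i}(y_i)\;\mathcal V(y)\,a(y_{j+1})\cdots a(y_k)\,\Omega_s\,dy,
\]
where
\begin{equation}\label{eq:three}
 \mathcal V(y)=\sum_{i>j}(U-U_{x_i})(y_i)+\sum_{j<i<i'}W(y_i-y_{i'})+\sum_{i>j}\WW_{y_i}.
\end{equation}
Write $\Omega_s=e^{-(u_k+\delta)\HH}\Omega_{t_k+2\delta}$, and apply \eqref{eq:product} with the time $u_i$ assigned to $a(y_i)$. This produces the factor $\Phi_{u_i}(y_i)$ for each $i>j$. We consider the three sums in \eqref{eq:three} in turn.

The first sum contributes $\prec\lambda^{-2}\prod_iG_i$ to $\|Y'(s)\|_{\mathrm{HS}}$, by \eqref{eq:taylor} and \eqref{eq:M}.

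In the second sum, $W(y_i-y_{i'})\ne0$ forces $|y_i-y_{i'}|\le C/\lambda$. Then one of $|y_i-x_i|$ and $|y_{i'}-x_{i'}|$ is at least $\frac13\lambda^{-1/(2d)}$. Use the pointwise bound in \eqref{eq:M} for that variable and the integral bound for the others. The contribution is $\prec\lambda^{1/2}\|W\|_1\prod_iG_i\le C\lambda^{-1/2}\prod_iG_i$.

For the third sum we use either \eqref{eq:W1} with $u=s-t_j$, or \eqref{eq:W2}. This puts one or two additional annihilation operators, at points within $C/\lambda$ of $y_i$, in front of the product. All the times $u_i$ are at least $\delta$, so in \eqref{eq:product} the additional operators can be given times in $[0,\delta)$, chosen as in the proof of \eqref{eq:pauli}. Each costs a factor $\prec(1+|y_i-x_i|)^{d/4}$, which is absorbed in $M_i$. By \eqref{eq:basic} and \eqref{eq:pauli}, the contribution is
\[
 \prec\min\Bigl(\lambda^{2-d}\Bigl(1+\frac1{s-t_j}\Bigr)^{d/4},\ \lambda^{2-d/2}\Bigr)\prod_iG_i\le\varepsilon(s-t_j)\prod_iG_i .
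\]
Integrating the three contributions in $s$ and using \eqref{eq:inteps} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
The upper bound on $R^{(k)}=\|Y_0\|_{\mathrm{HS}}^2$ follows from Proposition \ref{prop:pull} and Lemma \ref{lem:lower}.

For \eqref{eq:maintheta}, write $R^{(k)}_\theta=\Tr[\theta(\NN)Y_0^*Y_0]$ and use Proposition \ref{prop:pull} to replace $Y_0$ by $Y$. The result is the left-hand side of \eqref{eq:wick} with $f_i=g_i$ and $s_i=-t_i$. Proposition \ref{prop:wick}, applied to the functions $g_i/G_i$, gives
\[
 R^{(k)}_\theta=\omega(\theta(\NN))\det(C_{ij})+\bigO(\Lambda^{-A})\prod_iG_i^2,\qquad C_{ij}=\bigl\langle g_i,n(h_{x_i})e^{(t_i+t_j)h_{x_i}}g_j\bigr\rangle .
\]
We have $|C_{ij}|\le CG_iG_j$. By Lemma \ref{lem:lower}, it remains to show that $(C_{ij}-K(x_i,x_j))/(G_iG_j)$ is negligible.

Suppose $|x_i-x_j|\le\lambda^{1/4}$. By \eqref{eq:taylor}, the values and the gradients of $U_{x_i}$ and $U_{x_j}$ at $x_j$ differ by $\prec\lambda^{-3/2}$. By the explicit form of the heat kernel, $g_j$ then differs from $e^{-t_jh_{x_i}}(\cdot,x_j)$ by $\prec\lambda^{-3/2}G_j$ in $L^2$. After this replacement the exponentials cancel, and $C_{ij}$ becomes $n(h_{x_i})(x_i,x_j)=K(x_i,x_j)$.

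Suppose $|x_i-x_j|>\lambda^{1/4}$, so that $K(x_i,x_j)=0$. Split $g_i/G_i$ as in \eqref{eq:split}. The first piece contributes $\prec D^{-1/2}$. For $0\le u\le\beta$, the $r$-th derivative of $n(E)e^{uE}(1-\chi(DE))$ is $\bigO(D^r)$. So by \ref{R1} the other pieces contribute the inner product of a function regular at $x_i$ with a function regular at $x_j$, and this is $\prec_A\lambda^{-1/4}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:extreme}, \ref{thm:local} and \ref{thm:canonical}}\label{sec:limits}

\subsection{The outermost particles}

We first show that there are no particles beyond $\layer$. Apply \eqref{eq:product} with $k=1$, $u_1=1/4$ and $s=1/2$, and expand $U$ to second order around $x$ using \eqref{eq:basic}. For $U(x)\ge0$ this gives
\[
 R^{(1)}(x)^{1/2}\le Ce^{-U(x)/4+C|\nabla U(x)|^2}\le Ce^{-U(x)/8}.
\]
By the growth of $V$, it follows that
\begin{equation}\label{eq:far}
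 \int_{U>\Lambda^2}R^{(1)}(x)\,dx\le CL^de^{-\Lambda^2/8}\to0 .
\end{equation}

Let $\mathcal B\subset\Sigma\times[u_0,\infty)$ be a Borel set, and put $|\mathcal B|=\int_{\mathcal B}e^{-u}\,dS\,du$. Let $\mathcal B_L$ be the set of $x\in\layer$ with $U(x)>0$ and $(y(x),u(x))\in\mathcal B$. On the macroscopic scale $\layer$ shrinks to $\Sigma$, so normal coordinates have Jacobian $1+o(1)$ there. By \eqref{eq:height}, the measure $K(x,x)\,dx$ is therefore carried to $(1+o(1))e^{-u}\,dS\,du$.

On $\{U=0\}$ the height $u$ tends uniformly to $-\infty$, by Lemma \ref{lem:lower}. On $\{U=\Lambda^2\}$ it tends uniformly to $+\infty$, since $n(E)\le e^{-E}$ gives $n(h_x)(x',x')\le Ce^{-U_x(x')}$. Hence
\[
 \int_{\mathcal B_L}K(x,x)\,dx\to|\mathcal B| .
\]
Moreover, a ball of radius $\lambda^{1/4}$ projects to a subset of $\Sigma$ of diameter $\bigO(\lambda^{5/4}/L)$. Its contribution to this integral is thus $\bigO(L^{-1})$.

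The $k$-th factorial moment of the number of particles in $\mathcal B_L$ is $\int_{\mathcal B_L^k}R^{(k)}$. By the upper bound in Theorem \ref{thm:det}, the configurations with two points within distance $\lambda^{1/4}$ contribute $\prec L^{-1}$. For all other configurations the matrix in \eqref{eq:main} is diagonal. So the factorial moment tends to $|\mathcal B|^k$, and the number of particles in $\mathcal B_L$ is asymptotically Poisson with mean $|\mathcal B|$. The means and the void probabilities of all such sets thus converge to those of the Poisson process. Together with \eqref{eq:far}, this proves Theorem \ref{thm:extreme}(a).

In the radial case, part (a) says, in the original units, that
\[
 \Prob(\max_i|x_i|\le Lr_0+r)\to e^{-e^{-u}}\qquad\text{whenever}\qquad\mathcal A\int_r^\infty\varrho_{F,T}\to e^{-u}.
\]
At $T=0$, insert the asymptotics $\int_x^\infty\Ai^2\sim e^{-4x^{3/2}/3}/(8\pi x)$ into \eqref{eq:KFT} and apply Laplace's method in $p$. As $x\to+\infty$,
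\[
 \varrho_{F,0}(\ell x)\sim m\ell^{-d}(8\pi)^{-(d+1)/2}x^{-(d+3)/4}e^{-4x^{3/2}/3}.
\]
Integrating from $\ell x$ to infinity multiplies this by $\ell/(2\sqrt x)$, which gives (b). If $\liminf TL^{2/3}>0$, the inequalities $e^{-v}-e^{-2v}\le(1+e^v)^{-1}\le e^{-v}$ and the formula for the heat kernel give
\[
 \varrho_{F,T}(r)=m(T/4\pi)^{d/2}e^{-Fr/T+F^2/(12T^3)}\bigl(1+\bigO(e^{-Fr/T})\bigr).
\]
Since $b\to\infty$, this gives (c). \qed

\subsection{Local statistics}

In both parts of Theorem \ref{thm:local}, a bounded window lies in $\layer$ if $M$ is large. There the correlation functions are bounded, by \eqref{eq:pauli}. Center the coordinates at the window. For $x$ in it, $\beta$ converges in $[1,\infty]$ and the coefficients of the affine function $U_x$ converge. The limit of $U_x$ is a linear function in case (a), and the constant $u$ in case (b). So $h_x$ converges in the strong resolvent sense, to an operator without eigenvalues. Now
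\[
 n(h_x)(x,x')=\bigl\langle e^{-h_x/4}(\cdot,x),\ n(h_x)e^{h_x/2}\,e^{-h_x/4}(\cdot,x')\bigr\rangle .
\]
The functions $n(E)e^{E/2}$ are bounded by $1$ and converge uniformly away from $E=0$. Hence $K(x,x')$ converges to the kernel in the theorem, after the change of scale by $\lim\ell/\lambda$ in case (a).

Theorem \ref{thm:det} and dominated convergence now give local $L^1$ convergence of all correlation functions. A determinantal process is determined by its moments, so convergence in distribution follows. The spins are independent in the limit because the kernel is diagonal in the spin. \qed

\subsection{The canonical ensemble}

Let $X$ be one of the random variables whose mean was computed above, that is, a falling factorial of a particle count or the sum of a test function over $k$-tuples of distinct particles. Let $c_X$ be the limit of its mean. With \eqref{eq:maintheta} in place of \eqref{eq:main}, and since $|R^{(k)}_\theta|\le R^{(k)}$, the same computations show that
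\[
 \sum_N\Prob(\NN=N)\,\bigl|\E_NX-c_X\bigr|=\sup_\theta\bigl|\omega(\theta(\NN)X)-c_X\,\omega(\theta(\NN))\bigr|\to0 .
\]
Here we used that the grand canonical ensemble conditioned on $\NN=N$ is $\Prob_N$. By \eqref{eq:far}, the same holds with $c_X=0$ for the number of particles beyond $\layer$. Countably many such $X$ determine each limit in distribution.

Likewise, the supremum over $\theta$ in \eqref{eq:maintheta} can be taken at each fixed configuration. So in Theorem \ref{thm:local} the local $L^1$ distance between the canonical correlation functions and their limits tends to zero on average over $N$. Markov's inequality and a diagonal argument now produce the sets $I_L$. \qed

\end{document}
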